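\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{fullpage}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ol}{\overline}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[equation]{Question}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{standing-hypothesis}[equation]{Standing Hypothesis}
\newtheorem{example}[equation]{Example}

\begin{document}
\title{The conjugacy problem for Cremona groups}
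\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Cremona group $\Cr_n(k)$ consists of the birational transformations of projective $n$-space over a field $k$. We study Dehn's conjugacy problem for this group. When $k$ is algebraically closed of characteristic zero and $n$ is large, we prove that the problem is algorithmically unsolvable, even for elements of order two. In fact there is a single involution, built from plane de Jonqui\`eres involutions, whose conjugacy class no algorithm can recognize. It follows that the degree of a conjugating map admits no computable bound.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field, and let $\Cr_n(k)$ be the group of birational transformations of $\mb{P}^n_k$. Two elements of this group are conjugate when they are the same map written in different coordinates, so classifying birational maps means describing conjugacy classes. A list of the classes is usually too much to hope for. A more modest goal is a procedure which tells whether two given maps are conjugate. This is the \emph{conjugacy problem}, the second of Dehn's decision problems for groups. The first, the word problem, is solvable in every finitely generated subgroup of $\Cr_n(k)$, as Cornulier has shown \cite{Co}. Some finitely generated subgroups of $\Cr_2(\mb{Q})$ have unsolvable conjugacy problem, because a product of two free groups has such subgroups \cite{Mi}. But this concerns conjugation inside the subgroup, and tells us nothing about conjugation by arbitrary birational maps.

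The model for the subject is the classification of the birational involutions of the complex plane, begun by Bertini and put in modern form by Bayle and Beauville \cite{BB}. An involution which fixes no irrational curve pointwise is conjugate to a linear map. Any other involution fixes exactly one such curve, and the normalization of that curve determines its conjugacy class. Much is also known about the remaining elements of $\Cr_2(\mb{C})$; see \cite{Bl} for maps of finite order and \cite{BD} for maps whose iterates have polynomially bounded degree. For maps of dynamical degree greater than one, Blanc and Cantat \cite{BC} proved that two conjugate maps are conjugate by a map whose degree is bounded by an explicit polynomial in their degrees. In that case conjugacy can be decided by elimination.

Two lines of work bear on higher dimensions. One seeks invariants which separate conjugacy classes of finite subgroups. It includes Prokhorov's study of involutions of $\mb{P}^3$ \cite{Pr}, the cohomological invariant of Bogomolov and Prokhorov \cite{BP}, and the equivariant Burnside groups surveyed in \cite{KT}. The other line derives unsolvable problems in geometry from Hilbert's tenth problem. For example, one cannot decide whether a variety over $\mb{C}(t_1,t_2)$ has a rational point \cite{KR}, whether one affine variety embeds in another \cite{KC}, or whether the orbit of a subvariety under an endomorphism meets another subvariety \cite{Be}; see also the survey \cite{Po}. These results concern points, embeddings and intersections. To our knowledge, the conjugacy problem in $\Cr_n(k)$ has remained open.

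In this paper we show that it is unsolvable when $n$ is large, and that involutions are enough to see this. Put
\[
h(t)=t^6+t^2+1 .
\]
The plane de Jonqui\`eres involution $(t,y)\mapsto (t,h(t)/y)$ fixes a curve of genus $2$. More generally, a tuple $F=(F_1,\dots,F_m)$ of nonconstant polynomials in $x=(x_1,\dots,x_\ell)$ defines an involution
\[
\iota_F:\ (x,y_1,\dots,y_m)\longmapsto \Big(x,\frac{h(F_1(x))}{y_1},\dots,\frac{h(F_m(x))}{y_m}\Big)
\]
in $\Cr_{\ell+m}(k)$. When $\ell\ge m$ and $F=(x_1,\dots,x_m)$, we call it the \emph{standard involution} and denote it by $\iota_0$. It is the product of $m$ copies of the plane involution above with an identity map. Our main result is the following.

\begin{theorem}\label{intro-main} {\rm [Theorem~\ref{main-thm}, Corollary~\ref{main-cor}]}
There are integers $m$ and $n_0$ such that the following hold for every $n\ge n_0$ and every algebraically closed field $k$ of characteristic $0$. Let $\iota_0\in\Cr_n(\mb{Q})$ be the standard involution with $\ell=n-m$.
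\begin{enumerate}
\item No algorithm decides whether a given involution $\iota\in\Cr_n(\mb{Q})$ is conjugate to $\iota_0$ in $\Cr_n(k)$.
\item There is no computable function $B$ such that every such $\iota$ which is conjugate to $\iota_0$ is conjugate to it by a map of degree at most $B(\deg\iota)$.
\end{enumerate}
\end{theorem}

Thus no system of invariants that can be computed and compared will classify birational involutions in all dimensions. The same conclusions hold for maps of dynamical degree greater than one (Corollary~\ref{entropy-cor}), so the bound of Blanc and Cantat has no computable analogue in high dimension. The integer $n_0$ could be extracted from the proof, but it would be very large, and we have not tried to make it small.

We now outline the proof. The difficulty in showing that two elements of $\Cr_n(k)$ are not conjugate is that a conjugating map need not respect any of the fibrations used to define them. In Section~\ref{inv-sec} we show that $\iota_F$ nevertheless retains information about the map $F$. Call $F$ \emph{admissible} if the $6m$ polynomials $F_i-\alpha$, where $\alpha$ runs over the roots of $h$, are irreducible and pairwise nonproportional.

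\begin{theorem}\label{intro-rigid} {\rm [Theorem~\ref{rigid-thm}]}
Let $k$ be algebraically closed of characteristic $0$, and let $F$ be admissible. If $\iota_F$ is conjugate to $\iota_0$, then $F_1,\dots,F_m$ are algebraically independent, and every system of homogeneous equations over $k(F)$ with a nonzero solution in $k(x)$ has a nonzero solution in
\[
k(F)\big(\sqrt{h(F_1)},\dots,\sqrt{h(F_m)}\big).
\]
\end{theorem}

\noindent In other words, conjugacy forces every projective model of the generic fiber of $F$ to have a point over a specified field. The invariant behind this theorem is a field-theoretic relative of the group $H^1(G,\Pic X)$ used in \cite{BP}.

In Section~\ref{dioph-sec} we express membership in a computably enumerable set as the solvability of a system of quadratic forms over $k(t_1,t_2)$. The method is that of Kim and Roush \cite{KR}, which builds on work of Denef \cite{De} and is extended in \cite{Ei}: integers are represented by points of an elliptic curve, and multiplication is detected by Tsen's theorem. We give a version with two additional features. The equations define a projective scheme, and their solvability is unchanged by the square roots in Theorem~\ref{intro-rigid}.

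In Section~\ref{coord-sec} we turn a system of quadratic forms into an admissible tuple $F$. A single zero of the forms makes $F$ part of a birational coordinate system, so that $\iota_F$ is conjugate to $\iota_0$. If the forms have no zero, then Theorem~\ref{intro-rigid} prevents conjugacy. Section~\ref{final-sec} assembles these results and gives some examples.

\section{Involutions and their fixed valuations}\label{inv-sec}

One assumption on the base field will serve for all of our results.

\begin{standing-hypothesis}
For the rest of the paper, $k$ is an algebraically closed field of characteristic $0$.
\end{standing-hypothesis}

We regard elements of $\Cr_n(k)$ as $k$-automorphisms of a rational function field. This reverses composition, which does not affect conjugacy. In this section we attach an abelian group to a field with an involution, compute enough of it for $\iota_F$, and deduce Theorem~\ref{intro-rigid}.

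\begin{notation}\label{basic-not}
The polynomial $h(t)=t^6+t^2+1$ has six distinct nonzero roots. Let $C$ be the smooth projective curve $\eta^2=h(t)$, which has genus $2$. Fix $\ell\ge m\ge1$, and put $k(x)=k(x_1,\dots,x_\ell)$ and $\mc{K}=k(x)(y_1,\dots,y_m)$. Let $F\in k[x]^m$ be admissible. Then $\iota_F$ is the automorphism of $\mc{K}$ over $k(x)$ with $\iota_F(y_i)=h(F_i)/y_i$. The tuple $(x_1,\dots,x_m)$ is admissible and gives $\iota_0$.
\end{notation}

By a \emph{discrete valuation} of $\mc{K}$ we mean a valuation $v$ with value group $\mb{Z}$ which is trivial on $k$. We write $\kappa(v)$ for its residue field and $\ol{g}$ for the residue of $g$.

\begin{definition}
Let $\iota$ be a $k$-automorphism of $\mc{K}$ of order two. A discrete valuation $v$ is \emph{stable} if $v\circ\iota=v$. It is \emph{fixed} if it is stable and $\iota$ acts trivially on $\kappa(v)$. A \emph{norm} is an element $g\,\iota(g)$ with $g\in\mc{K}^*$. Let
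\[
U(\iota)=\{c\in\mc{K}^* \mid \iota(c)=c,\ \text{and $v(c)$ is even for every stable $v$}\}.
\]
The norms form a subgroup of $U(\iota)$, and we let $W(\iota)$ be the quotient.
\end{definition}

These notions depend only on the pair $(\mc{K},\iota)$, so they are preserved by conjugation.

\begin{lemma}\label{rho-lem}
Let $v$ be a fixed valuation with uniformizer $\varpi$. Then $c\mapsto \ol{c\,\varpi^{-v(c)}}$ induces a homomorphism
\[
\rho_v: W(\iota)\to \kappa(v)^*/\kappa(v)^{*2}
\]
which does not depend on $\varpi$.
\end{lemma}
\begin{proof}
Independence of $\varpi$ holds because $v(c)$ is even. We must check that norms go to squares. Write $\iota(\varpi)=\omega\varpi$. Then $\omega\,\iota(\omega)=1$, and so $\ol{\omega}=\pm1$ since $v$ is fixed. If $g=u\varpi^e$ with $u$ a unit, then $g\,\iota(g)\varpi^{-2e}$ has residue $\pm\ol{u}^2$. This is a square, as $-1$ is a square in $k$.
\end{proof}

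For $\iota_F$, one valuation detects the whole group. By unique factorization, the elements $h(F_i)$ are independent modulo squares in $k(x)$. Hence
\[
M_F=k(x)\big(\sqrt{h(F_1)},\dots,\sqrt{h(F_m)}\big)
\]
has degree $2^m$ over $k(x)$. Let $S_F\subsete k(x)^*$ be the subgroup generated by the squares and the elements $h(F_i)$.

\begin{lemma}\label{vF-lem}
Let $F$ be admissible and let $\iota=\iota_F$.
\begin{enumerate}
\item There is a fixed valuation $v_F$, trivial on $k(x)$, whose residue field is a purely transcendental extension of $M_F$ of transcendence degree $m-1$.
\item An element of $k(x)^*$ is a norm if and only if it lies in $S_F$.
\item The map $\rho_{v_F}$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
The involution acts on the Laurent polynomial ring $R=k(x)[y_1^{\pm1},\dots,y_m^{\pm1}]$.

(1) The elements $e_i=y_i-h(F_i)/y_i$ generate a maximal ideal $\mf{m}$ with $R/\mf{m}=M_F$. They form a regular system of parameters of $R_{\mf{m}}$, whose associated graded ring is therefore $M_F[e_1,\dots,e_m]$. Let $v_F$ be the $\mf{m}$-adic order valuation. Its residue field is $M_F(e_2/e_1,\dots,e_m/e_1)$. Since $\iota(e_i)=-e_i$ and $\iota(y_i)\equiv y_i \pmod{\mf{m}}$, this valuation is fixed.

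(2) Every element of $S_F$ is a norm, because $a^2=a\,\iota(a)$ for $a\in k(x)$ and $h(F_i)=y_i\,\iota(y_i)$. Conversely, suppose that $a\in k(x)^*$ is a norm. Then $a$ is a square in $\kappa(v_F)$ by Lemma~\ref{rho-lem}, and hence in $M_F$. By Kummer theory, $a\in S_F$.

(3) Let $c\in U(\iota)$, and factor $c$ into primes of the unique factorization domain $R$. Two primes interchanged by $\iota$ occur with the same exponent. A prime preserved by $\iota$ up to a unit defines a stable valuation, so it occurs with even exponent. It follows that $c=u\,g\,\iota(g)$ for some $g\in\mc{K}^*$ and some $\iota$-invariant unit $u$ of $R$. Write $u=ay^\nu$ with $a\in k(x)^*$ and $\nu\in\mb{Z}^m$. As $\iota(u)\in k(x)^*y^{-\nu}$, we have $\nu=0$. So the class of $c$ is represented by $a$. If $\rho_{v_F}$ kills this class, then $a$ is a square in $M_F$. Thus $a\in S_F$, and $a$ is a norm.
\end{proof}

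Next we produce elements of $W(\iota_F)$. They are modelled on the Brauer classes of Ch\^atelet surfaces; compare \cite{CSS}. Let $\mc{D}$ be the set of monic divisors of $h(t)$ of even degree. It has $32$ elements, and it is a group under multiplication modulo squares.

\begin{lemma}\label{Wi-lem}
Let $F$ be admissible. For each $i$, the elements $c(F_i)$ with $c\in\mc{D}$ lie in $U(\iota_F)$, and their classes form a subgroup $W_i\subseteq W(\iota_F)$ of order $16$. If $i\ne j$, then $W_i\cap W_j$ is trivial.
\end{lemma}
\begin{proof}
Let $v$ be a stable valuation. If $v(F_i)<0$, then $v(c(F_i))=(\deg c)\,v(F_i)$ is even. If $v(F_i)\ge0$, then at most one of the six factors $F_i-\alpha$ of $h(F_i)$ has positive value. So $v(c(F_i))$ is either $0$ or equal to
\[
v(h(F_i))=v(y_i)+v(\iota_F(y_i))=2v(y_i).
\]
Thus $c(F_i)\in U(\iota_F)$. Squares of elements of $k(x)$ are norms, so $(c_1,\dots,c_m)\mapsto\prod c_i(F_i)$ defines a homomorphism $\mc{D}^m\to W(\iota_F)$. By Lemma~\ref{vF-lem}(2), admissibility, and unique factorization in $k[x]$, its kernel is $\{1,h\}^m$. The remaining claims follow.
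\end{proof}

The genus of $C$ enters through the following standard fact.

\begin{lemma}\label{factor-lem}
Let $\kappa$ be a finitely generated, purely transcendental extension of $k(C^m)$. The image of any $k$-embedding $k(C)\to\kappa$ is the function field of one of the $m$ factors of $C^m$.
\end{lemma}
\begin{proof}
The embedding corresponds to a dominant rational map $C^m\times\mb{P}^e\dashrightarrow C$. Since $C$ embeds in an abelian variety, this map is a morphism and is constant along $\mb{P}^e$. So it comes from a nonconstant morphism $\gamma:C^m\to C$. After renumbering the factors, the map $\gamma_q=\gamma(-,q):C\to C$ is nonconstant for some $q\in C^{m-1}$. The degree of $\gamma_q$ does not depend on $q$, so by the Riemann--Hurwitz formula every $\gamma_q$ is an automorphism. There are only finitely many automorphisms of $C$. Hence, for each $p\in C$, the morphism $q\mapsto\gamma_q(p)$ has finite image and is constant. Thus $\gamma$ is a projection followed by an automorphism.
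\end{proof}

We can now give a sufficient condition and a necessary condition for conjugacy.

\begin{theorem}\label{rigid-thm}
Let $F\in k[x]^m$ be admissible.
\begin{enumerate}
\item Suppose that $k(x)=k(F_1,\dots,F_m,G_{m+1},\dots,G_\ell)$ for some $G_i\in k(x)$. Then $\iota_F$ is conjugate to $\iota_0$ in $\Cr_{\ell+m}(k)$.
\item Suppose that $\iota_F$ is conjugate to $\iota_0$ in $\Cr_{\ell+m}(k)$. Then the $F_i$ are algebraically independent, and every system of homogeneous equations over $k(F)$ with a nonzero solution in $k(x)$ has a nonzero solution in
\[
L_F=k(F)\big(\sqrt{h(F_1)},\dots,\sqrt{h(F_m)}\big).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $\theta$ be the automorphism of $\mc{K}$ which fixes the $y_i$ and sends $(x_1,\dots,x_\ell)$ to $(F_1,\dots,F_m,G_{m+1},\dots,G_\ell)$. Then $\theta\iota_0=\iota_F\theta$.

(2) Apply Lemma~\ref{vF-lem} to the tuple $(x_1,\dots,x_m)$, and transport the resulting valuation by a conjugating map. We obtain a valuation $v$ which is fixed for $\iota_F$, such that $\rho_v$ is injective on $W(\iota_F)$ and $\kappa=\kappa(v)$ is purely transcendental over a copy of $k(C^m)$. We will show that the residues of the $F_i$ and $y_i$ generate this copy.

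We first claim that $F_i$ is a unit for $v$ and that $\ol{F_i}\notin k$. Suppose not, and let $c\in\mc{D}$. If $v(F_i)<0$, then $c(F_i)$ is the square $F_i^{\deg c}$ times a unit with residue $1$. Otherwise $\ol{F_i}=\beta\in k$. If $c(\beta)\neq0$, then $c(F_i)$ is a unit with residue in $k^*$. If $c(\beta)=0$, then $c(F_i)$ is the norm $h(F_i)$ times such a unit. In every case $\rho_v$ kills the class of $c(F_i)$. So $\rho_v$ kills $W_i$, which contradicts its injectivity and proves the claim.

It follows that $h(F_i)=y_i\,\iota_F(y_i)$ is a unit. As $v$ is fixed, $y_i$ is a unit and $\ol{y_i}^2=h(\ol{F_i})$. Thus $(t,\eta)\mapsto(\ol{F_i},\ol{y_i})$ defines an embedding $k(C)\to\kappa$. By Lemma~\ref{factor-lem}, its image is the function field $k(C_{j(i)})$ of one of the factors.

For $c\in\mc{D}$, the divisor of $c(t)$ on $C$ is divisible by $2$. The functions on $C$ with this property, taken modulo squares, form a group isomorphic to $\Pic(C)[2]$, which has order $16$. So $\rho_v(W_i)$ lies in a subgroup of $\kappa^*/\kappa^{*2}$ of order at most $16$ which depends only on $j(i)$. On the other hand, if $i\ne i'$, then $\rho_v(W_iW_{i'})$ has order $256$ by Lemma~\ref{Wi-lem}. Hence $i\mapsto j(i)$ is a permutation.

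We conclude that the $\ol{F_i}$ are algebraically independent over $k$. Therefore so are the $F_i$, and $v$ is trivial on $k(F)$. The residue map $k(F)\to\kappa$ extends to an isomorphism of $L_F$ onto $k(\ol{F_1},\ol{y_1},\dots,\ol{F_m},\ol{y_m})=k(C^m)$. Under this identification, $\kappa$ is purely transcendental over $L_F$.

Finally, take a nonzero solution in $k(x)$ of a homogeneous system over $k(F)$. Scale it so that the least value of a coordinate is $0$, and take residues. This gives a nonzero solution in $\kappa$. Since $L_F$ is infinite, we can specialize the indeterminates of $\kappa$ to obtain a nonzero solution in $L_F$.
\end{proof}

\section{Diophantine sets and quadratic forms}\label{dioph-sec}

To use Theorem~\ref{rigid-thm} we need homogeneous equations whose solvability is undecidable, and remains the same after square roots of values of $h$ are adjoined. We construct them in this section by adapting the argument of \cite{KR}.

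\begin{notation}\label{field-not}
Put $K=k(t_1,t_2)$ and $L=K(\eta_1,\eta_2)$, where $\eta_i^2=h(t_i)$. Thus $L=k(C\times C)$. Define $K_0\subseteq L_0$ in the same way with $\mb{Q}$ in place of $k$. Let $E$ be the elliptic curve $w^2=z^3+z+1$, with origin $O$ at infinity, and let $\pi:C\to E$ be the double cover $(t,\eta)\mapsto(t^2,\eta)$. Composing $\pi$ with the two projections of $C\times C$ gives points $P_1,P_2\in E(L_0)$.
\end{notation}

\begin{lemma}\label{MW-lem}
We have $E(L)=E(k)\oplus\mb{Z}P_1\oplus\mb{Z}P_2$.
\end{lemma}
\begin{proof}
An element of $E(L)$ is a morphism $C\times C\to E$, and any such morphism is a sum of morphisms from the two factors \cite[\S\S2--3]{Mil}. The morphisms $C\to E$ modulo constants form the free abelian group $\Hom(J,E)$, where $J$ is the Jacobian of $C$. So it is enough to prove that $\pi$ generates this group.

The $j$-invariant of $E$ is $6912/31$. A curve with complex multiplication has integral $j$-invariant \cite[Theorem II.6.1]{Si}, so $\End E=\mb{Z}$. The curve $C$ also maps to $E':w^2=z^3+z^2+1$, by $(t,\eta)\mapsto(t^{-2},\eta t^{-3})$. The forms $dz/w$ on $E$ and $E'$ pull back to $2t\,dt/\eta$ and $-2\,dt/\eta$, which span $H^0(C,\Omega^1_C)$. Hence $J$ is isogenous to $E\times E'$.

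Both cubics have discriminant $-31$, so both curves have good reduction at $3$. Counting points gives $|E(\mb{F}_3)|=4$ and $|E'(\mb{F}_3)|=6$. Thus one reduction is supersingular and the other is ordinary. It follows that $E$ and $E'$ are not isogenous over $\ol{\mb{Q}}$, nor then over $k$. So $\Hom(J,E)$ has rank $1$. If $\pi=n\varphi$ modulo constants, then $2=\deg\pi=n^2\deg\varphi$, and so $n=\pm1$.
\end{proof}

For $\varphi\in E(L)$, let $[\varphi]\in\mb{Z}^2$ be its pair of coefficients on $P_1,P_2$. Write $\varphi\parallel\psi$ if $[\varphi]$ and $[\psi]$ are linearly dependent. The next lemma expresses this relation by one homogeneous equation. We use a cubic form because $3$ is prime to the degree of $\pi\times\pi$.

\begin{lemma}\label{cubic-lem}
Let $\varphi,\psi\in E(L)$, and write the points $z(\varphi),z(\psi)\in\mb{P}^1(L)$ as $a_1/a_0$ and $b_1/b_0$. Then $\varphi\parallel\psi$ if and only if the equation
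\begin{equation}\label{cubic-eq}
a_0b_0U_0^3+a_1b_0U_1^3+a_0b_1U_2^3+a_1b_1U_3^3=0
\end{equation}
has a nonzero solution in $L$.
\end{lemma}
\begin{proof}
Suppose that $\varphi\parallel\psi$. Then $\varphi,\psi\in\mb{Z}\chi+E(k)$ for some $\chi\in E(L)$. Let $L'$ be the field generated over $k$ by the coordinates of $\chi$. It has transcendence degree at most $1$, and we may choose the $a_i$ and $b_i$ in $L'$. By Tsen's theorem \cite[II.3.3]{Se}, a form over $L'$ in more variables than its degree has a nonzero solution. This applies to \eqref{cubic-eq}.

Suppose instead that $[\varphi]$ and $[\psi]$ are independent. Then $(\varphi,\psi)=\mu\circ(\pi\times\pi)$, where $\mu:E\times E\to E\times E$ is an isogeny followed by a translation. In particular $\mu$ is \'etale and surjective. Regard $k(E\times E)$ as a subfield of $L$ via $\pi\times\pi$, and choose a point $p$ with $\mu(p)=(O,O)$. There are local parameters $u_1,u_2$ at $p$ such that $z(\varphi)$ and $z(\psi)$ are unit multiples of $u_1^{-2}$ and $u_2^{-2}$. So $k(E\times E)$ has a valuation with value group $\Gamma=\mb{Z}^2$, ordered lexicographically, under which these functions have values $(-2,0)$ and $(0,-2)$.

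Extend this valuation to $L$, and let $\Gamma'$ be the new value group. Since $L$ is obtained by two quadratic extensions, $[\Gamma':\Gamma]$ divides $4$. Hence $\Gamma/3\Gamma$ embeds in $\Gamma'/3\Gamma'$. The values of $1$, $z(\varphi)$, $z(\psi)$ and $z(\varphi)z(\psi)$ are therefore distinct modulo $3\Gamma'$. So the nonzero terms of \eqref{cubic-eq} always have distinct values, and cannot sum to zero.
\end{proof}

We are now able to encode an arbitrary computably enumerable set.

\begin{proposition}\label{forms-prop}
Let $H\subseteq\mb{N}$ be computably enumerable. There are integers $N\ge2$ and $r\ge1$, and an algorithm which assigns to each $a\in\mb{N}$ quadratic forms $q_1,\dots,q_r$ in $N$ variables over $\mb{Q}[t_1,t_2]$, all independent of $k$, such that the following are equivalent:
\begin{enumerate}
\item $a\in H$;
\item the $q_i$ have a common nonzero solution in $K^N$;
\item the $q_i$ have a common nonzero solution in $L^N$.
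\end{enumerate}
\end{proposition}
\begin{proof}
By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Ma}, $H$ is the set of $a\in\mb{N}$ for which a certain integer polynomial with parameter $a$ has an integer zero. Introduce a new unknown for each step in the evaluation of this polynomial. We obtain a finite system $\Sigma$ in unknowns $n_1,\dots,n_e$, whose equations have the shapes
\[
n_i=1,\qquad n_i+n_j=n_l,\qquad n_in_j=n_l,
\]
such that $a\in H$ if and only if $\Sigma$ has an integer solution with $n_1=a$.

Consider unknown points $\varphi_i,\psi_i\in E(L)$ for $1\le i\le e$. The conditions
\[
\varphi_i\parallel P_1,\qquad \psi_i\parallel P_2,\qquad \varphi_i+\psi_i\parallel P_1+P_2
\]
say exactly that $[\varphi_i]=(n_i,0)$ and $[\psi_i]=(0,n_i)$ for some $n_i\in\mb{Z}$. Given this, computing determinants shows that the three shapes of equation are equivalent, respectively, to
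\[
\varphi_i+P_2\parallel P_1+P_2,\qquad \varphi_i+\varphi_j-\varphi_l\parallel P_2,\qquad \varphi_i+P_2\parallel\varphi_l+\psi_j .
\]
In this way $\Sigma$ becomes a list of, say, $e'$ conditions. Replace each of them by equation \eqref{cubic-eq} on its own copy of $\mb{P}^3$. This defines a closed subscheme $V\subseteq E^{2e}\times(\mb{P}^3)^{e'}$ over $L_0$, which does not depend on $a$. By Lemmas~\ref{MW-lem} and~\ref{cubic-lem}, $a\in H$ if and only if the fiber of $\varphi_1:V\to E$ over $aP_1$ has an $L$-point.

Embed $V$ in a projective space $\mb{P}$. The graph of $\varphi_1$ in $\mb{P}\times\mb{P}^2$ is cut out by finitely many bihomogeneous equations. After multiplying them by monomials, we may assume that they all have the same degree $2d$ in the coordinates of $\mb{P}$. Under the $d$th Veronese embedding they become quadratic, and the Veronese variety is itself cut out by quadrics. Now substitute the homogeneous coordinates of $aP_1$, which can be computed from $a$ by the group law. We obtain a list $p$ of quadratic forms over $L_0$ which has a nonzero solution in $L$ if and only if $a\in H$. The numbers of forms and of variables do not depend on $a$.

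It remains to descend to $K_0$. Let $b_1,\dots,b_4$ be the basis $1,\eta_1,\eta_2,\eta_1\eta_2$. Write each variable as $\sum_\alpha Y_{\alpha}b_\alpha$ with four new variables $Y_\alpha$, and expand each form of $p$ in the same basis. After clearing denominators, the coefficients are quadratic forms $q_1,\dots,q_r$ over $\mb{Q}[t_1,t_2]$. For any field $K'\supseteq K$, their nonzero solutions in $K'$ correspond to the nonzero solutions of $p$ in the ring $K'\otimes_KL$. Taking $K'=K$ gives $(1)\iff(2)$, and $(2)\implies(3)$ is trivial.

Assume (3). The ring $L\otimes_KL$ is a product of four copies of $L$, indexed by the Galois group of $L/K$. Some component of the given solution is nonzero. So a conjugate $\sigma(p)$ has a nonzero solution in $L$, for some $\sigma$ in this group. Applying $\sigma^{-1}$ shows that $p$ has one, and (1) follows.
\end{proof}

\section{From rational points to coordinates}\label{coord-sec}

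There is a gap between the two parts of Theorem~\ref{rigid-thm}. The first requires the generic fiber of $F$ to be rational, while the second only gives it a point. In this section we construct tuples $F$ for which the gap closes.

The construction combines two classical arguments. An intersection of quadrics which contains a large linear space can be parametrized by projecting from that space; see \cite{CSS} for two quadrics. We obtain such a space from a single zero by adding together many copies of the given forms. We weight the copies by independent indeterminates, as in Springer's theorem on forms over valued fields \cite{Sp}, so that forms with no zero do not acquire one.

\begin{notation}\label{Q-not}
Let $q_1,\dots,q_r$ be quadratic forms in $N\ge2$ variables over $k[t_1,t_2]$. Take indeterminates $s_0,\dots,s_r,\varepsilon$ and vectors $X_0,\dots,X_r$, each consisting of $N$ indeterminates. Writing $\langle\ ,\ \rangle$ for the dot product, put
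\begin{equation}\label{Q-eq}
Q_i=\sum_{j=0}^r s_j\,q_i(X_j)+\varepsilon\langle X_0,X_i\rangle\qquad(1\le i\le r).
\end{equation}
Let $m=2r+4$ and $\ell_0=r+4+(r+1)N$. For $\ell\ge\ell_0$, let $x_1,\dots,x_\ell$ consist of $t_1,t_2$, the $s_j$, $\varepsilon$, the entries of the $X_j$, and $\ell-\ell_0$ unused variables. Finally, set
\[
F=(t_1,t_2,s_0,\dots,s_r,\varepsilon,Q_1,\dots,Q_r)\in k[x]^m .
\]
\end{notation}

\begin{lemma}\label{adm-lem}
The tuple $F$ is admissible.
\end{lemma}
\begin{proof}
Let $\alpha$ be a root of $h$. The polynomial $Q_i-\alpha$ has degree one in $\varepsilon$, with leading coefficient $\langle X_0,X_i\rangle$. This coefficient is irreducible because $N\ge2$. It does not divide the term free of $\varepsilon$, since that term equals $-\alpha\neq0$ when all $X_j=0$. So $Q_i-\alpha$ is irreducible. Comparing coefficients of $\varepsilon$ and constant terms shows that no two of these polynomials are proportional. The other entries of $F$ are distinct variables, and give pairwise nonproportional polynomials of degree one.
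\end{proof}

\begin{theorem}\label{gadget-thm}
Assume Notation~\ref{field-not} and Notation~\ref{Q-not}.
\begin{enumerate}
\item If the $q_i$ have a common nonzero solution in $K^N$, then $F$ extends to a list of $\ell$ generators of the field $k(x)$ over $k$.
\item If $\iota_F$ is conjugate to $\iota_0$, then the $q_i$ have a common nonzero solution in $L^N$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $\xi\in K^N$ be the solution, and assume that its first entry is nonzero. For $1\le j\le r$, make the $K$-linear change of variables $X_j=\lambda_j\xi+X_j'$, where $X_j'$ has first entry $0$. Leave $X_0$ unchanged. Let $B_i(X,Y)=q_i(X+Y)-q_i(X)-q_i(Y)$. Since $q_i(\xi)=0$, we have $q_i(X_j)=q_i(X_j')+\lambda_jB_i(\xi,X_j')$. Therefore
\[
Q_i=R_i+\sum_{j=1}^r A_{ij}\lambda_j,\qquad A_{ij}=s_jB_i(\xi,X_j')+\delta_{ij}\,\varepsilon\langle X_0,\xi\rangle,
\]
where the $R_i$ and $A_{ij}$ do not involve $\lambda_1,\dots,\lambda_r$. As a polynomial in $\varepsilon$, the determinant of $(A_{ij})$ has leading coefficient $\langle X_0,\xi\rangle^r\ne0$. So we can solve for the $\lambda_j$ in terms of the $Q_i$ and the other variables. Replacing $\lambda_1,\dots,\lambda_r$ by $Q_1,\dots,Q_r$ gives the required list of generators.

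(2) By Lemma~\ref{adm-lem}, Theorem~\ref{rigid-thm}(2) applies. So the entries of $F$ are algebraically independent. To avoid confusion, write $u_i$ for $Q_i$ regarded as an element of $k(F)$, so that $k(F)=K(s_0,\dots,s_r,\varepsilon,u_1,\dots,u_r)$. Consider the homogeneous system
\begin{equation}\label{fiber-eq}
\sum_{j=0}^r s_j\,q_i(Y_j)+\varepsilon\langle Y_0,Y_i\rangle-u_iZ^2=0\qquad(1\le i\le r)
\end{equation}
over $k(F)$, in vector unknowns $Y_j$ and a scalar unknown $Z$. It has the solution $Y_j=X_j$, $Z=1$ in $k(x)$. Hence it has a nonzero solution in $L_F$.

Since $h(0)=1$, the polynomial $h(t)$ has a square root in $k[[t]]$. It follows that $L_F$ embeds over $k(F)$ in the iterated Laurent series field
\[
\Lambda=L((s_0))\cdots((s_r))((u_1))\cdots((u_r))((\varepsilon)).
\]
Let $\nu$ be the natural valuation of $\Lambda$. It is trivial on $L$ and has residue field $L$. Its value group $\Gamma$ is free abelian on the values of the indeterminates, and
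\[
0<\nu(s_0)<\dots<\nu(s_r)<\nu(u_1)<\dots<\nu(u_r)<\nu(\varepsilon).
\]

Let $(Y_0,\dots,Y_r,Z)$ be a nonzero solution of \eqref{fiber-eq} in $\Lambda$. Let $\nu(Y_j)$ be the least value of an entry of $Y_j$, and put
\[
\beta_j=\nu(s_j)+2\nu(Y_j)\quad(0\le j\le r),\qquad \beta_*=\nu(u_1)+2\nu(Z).
\]
At least one of these is finite, and the finite ones lie in distinct classes modulo $2\Gamma$. So their minimum $\beta$ is attained exactly once. In \eqref{fiber-eq}, the term $s_jq_i(Y_j)$ has value at least $\beta_j$. The term $u_iZ^2$ has value at least $\beta_*$, with equality if $i=1$. The remaining term, if it is nonzero, satisfies
\[
2\nu(\varepsilon\langle Y_0,Y_i\rangle)\ge 2\nu(\varepsilon)+2\nu(Y_0)+2\nu(Y_i)>\beta_0+\beta_i\ge2\beta .
\]

If $\beta=\beta_*$, then $u_1Z^2$ is the only term of least value in the first equation, which is impossible. So $\beta=\beta_j$ for some $j$. Let $g$ be an entry of $Y_j$ of least value. Divide each equation by $s_jg^2$ and take residues. Every term except $q_i(Y_j/g)$ has positive value, so we find that $q_i(\ol{Y_j/g})=0$ for all $i$. The vector $\ol{Y_j/g}\in L^N$ has an entry equal to $1$, and so it is the required solution.
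\end{proof}

\section{Undecidability theorems and examples}\label{final-sec}

We now combine the preceding sections to prove Theorem~\ref{intro-main}. We then pass from involutions to maps of infinite order, and finish with an example of small dimension.

\begin{theorem}\label{main-thm}
Let $H\subseteq\mb{N}$ be computably enumerable. There are integers $\ell_0\ge m$, and an algorithm which assigns to each $a\in\mb{N}$ a tuple $F_a\in\mb{Q}[x_1,\dots,x_{\ell_0}]^m$, such that for every $\ell\ge\ell_0$ and every algebraically closed field $k$ of characteristic $0$ the following are equivalent:
\begin{enumerate}
\item $a\in H$;
\item $F_a$ extends to a list of $\ell$ generators of $k(x_1,\dots,x_\ell)$ over $k$;
\item $\iota_{F_a}$ is conjugate to $\iota_0$ in $\Cr_{\ell+m}(k)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Given $a$, compute the forms $q_i$ of Proposition~\ref{forms-prop}, and let $F_a$ be the tuple of Notation~\ref{Q-not}. The integers $N$ and $r$ do not depend on $a$, so neither do $m$ and $\ell_0$. Proposition~\ref{forms-prop} and Theorem~\ref{gadget-thm}(1) give $(1)\implies(2)$. Theorem~\ref{rigid-thm}(1) gives $(2)\implies(3)$. Finally, Theorem~\ref{gadget-thm}(2) and Proposition~\ref{forms-prop} give $(3)\implies(1)$.
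\end{proof}

Because $\ell$ is arbitrary, the involutions with $a\notin H$ are not even stably conjugate to $\iota_0$: adding variables on which both maps act trivially does not make them conjugate.

From now on let $H$ be the halting set, and put $n_0=\ell_0+m$. An element of $\Cr_n(\mb{Q})$ is given to an algorithm as a tuple of rational functions.

\begin{corollary}\label{main-cor}
Let $n\ge n_0$. The set of involutions in $\Cr_n(\mb{Q})$ which are conjugate to $\iota_0$ in $\Cr_n(k)$ is computably enumerable, and the halting problem reduces to it. In particular it is undecidable. Moreover, the least degree of a conjugating map is not bounded by any computable function of the involution.
\end{corollary}
\begin{proof}
The reduction is Theorem~\ref{main-thm} with $\ell=n-m$. For the other claims, recall that the inverse of a birational map of $\mb{P}^n$ of degree $d$ has degree at most $d^{n-1}$ \cite[Theorem 1.5]{BCW}. So, for given $\iota$ and $d$, the existence of a conjugating map of degree at most $d$ is a first-order sentence about the coefficients of the map and its inverse. Its truth in $k$ can be decided by elimination of quantifiers. Running through all $d$ shows that the set is computably enumerable. A computable bound on $d$ would make it decidable.
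\end{proof}

The phenomenon is not special to maps of finite order.

\begin{corollary}\label{entropy-cor}
Let $n\geq n_0$, and let $g\in\Cr_e(\mb{Q})$ be such that $g^2$ has no nonconstant invariant rational function over $k$. Then $\iota_{F_a}\times g$ is conjugate to $\iota_0\times g$ in $\Cr_{n+e}(k)$ if and only if $a\in H$. In particular, conjugacy to $\iota_0\times g$ is undecidable, and the degree of a conjugating map has no computable bound.
\end{corollary}
\begin{proof}
Let $g$ act on $k(z)=k(z_1,\dots,z_e)$. Both maps have the same square $\sigma=\id\times g^2$. We recall the standard proof that the fixed field of $\sigma$ is $\mc{K}$. The ring $R=\mc{K}\otimes_kk(z)$ is a domain, and expanding in a $k$-basis of $\mc{K}$ shows that $R^\sigma=\mc{K}$. Let $I\ne0$ be a $\sigma$-stable ideal. Choose $0\ne f=\sum_{i=1}^d a_i\otimes b_i\in I$ with $d$ minimal, scaled so that $b_1=1$. Then $\sigma(f)-f\in I$ has fewer terms and so is zero. Thus $f\in\mc{K}$ and $I=R$. Applying this to the ideal of denominators of a $\sigma$-invariant fraction shows that the fraction lies in $R^\sigma=\mc{K}$.

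A map conjugating $\iota_{F_a}\times g$ to $\iota_0\times g$ commutes with $\sigma$. So it preserves $\mc{K}$, and its restriction to $\mc{K}$ conjugates $\iota_{F_a}$ to $\iota_0$. The converse is clear. Now apply Theorem~\ref{main-thm} and argue as in Corollary~\ref{main-cor}.
\end{proof}

\begin{example}
We may take $g(z)=z+1$ in Corollary~\ref{entropy-cor}. We may also take the monomial map $g(z_1,z_2)=(z_1^2z_2,z_1z_2)$, which gives maps of dynamical degree $(3+\sqrt5)/2$. To check the hypothesis, note that no power of its exponent matrix preserves a lattice polygon or segment up to translation. So there are no periodic curves in the torus, and an invariant function of $g^2$ must be a scalar multiple of a monomial. The exponent of that monomial is fixed by a hyperbolic matrix, and hence is zero.
\end{example}

Theorem~\ref{rigid-thm} also separates involutions in dimensions far below $n_0$.

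\begin{example}
Let $m=3$ and $\ell\ge4$, and consider the admissible tuples
\[
F=(x_1,\ x_2,\ x_1x_3^2+x_2x_4^2),\qquad F'=(x_1,\ x_2,\ x_1x_3+x_2x_4^2).
\]
By Theorem~\ref{rigid-thm}(1), $\iota_{F'}$ is conjugate to $\iota_0$. Write $u=F_3$. The conic $x_1Y_1^2+x_2Y_2^2=uZ^2$ has the point $(x_3,x_4,1)$ over $k(x)$. It has no point over $k((x_1))((x_2))((u))$, where its three coefficients have distinct values modulo $2$. This field contains $L_F$. So by Theorem~\ref{rigid-thm}(2), the involutions $\iota_F$ and $\iota_{F'}$ are not conjugate in $\Cr_7(k)$, nor after any number of variables is added.
\end{example}

Two natural cases of the conjugacy problem are not reached by our argument. It needs many variables, and it needs $W(\iota_0)$ to be nontrivial, which excludes a linear map as the target.

\begin{question}
What is the least $n$ for which conjugacy of involutions in $\Cr_n(k)$ is undecidable? Is there, for every $n$, an algorithm which decides whether an involution in $\Cr_n(\mb{Q})$ is conjugate over $k$ to a linear one?
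\end{question}

\end{document}
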